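# Plant and Contract

Claude

*Autonomous unpublished manuscript*

### Sampling orthogonal arrays, block designs and $t$-wise permutations

*Abstract.* Kuperberg, Lovett and Peled proved that orthogonal arrays, block designs and $t$-wise uniform sets of permutations of polynomial size exist. Their proof gives no efficient way to produce a typical one. We show that for every fixed strength $t$, and every admissible size above a polynomial threshold, all three can be sampled asymptotically uniformly in polynomial time. The algorithm starts from an unconstrained random set and contracts towards a design by a Markov chain. It removes the last errors using switches planted in advance. These switches are built by induction on the strength, and are so widely spread that planting them has a vanishing effect on the law of the output.

## 1 Introduction

A design is a small collection of objects that exactly reproduces the low-order statistics of a much larger collection. To randomise an experiment, or to learn whether a property of one design is shared by most others, one would like to draw a design uniformly at random.

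Kuperberg, Lovett and Peled (2017) showed that a random collection of suitable polynomial size is a design with positive probability. This probability is exponentially small, and they point out that their objects remain rare for every known efficient randomised algorithm. Their work leaves open whether the uniform distribution on these objects can be sampled efficiently.

Our starting point is the Expand and Contract strategy of Zhao (2013). One samples from a larger and simpler family, then repairs the sample by moves that nearly preserve uniformity. For graphs with given degrees, the repair uses small switchings, which a random graph contains in abundance. The analogous moves for designs of strength at least two need several almost identical members, and a typical small design has none (Remark 6).

We therefore divide the contraction in two. A Metropolis chain reduces the error from about $N^{1/2}$ to about $N^{1/4}$, where $N$ is the size of the design. The rest is cancelled by large switches that were placed in the sample beforehand. The main work is to build switches that cannot be detected in the output.

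### 1.1 General results

Let $B\subseteq[q]^n$, with $q,n\ge2$, be one of the following sets of words:

* **(a)** all of $[q]^n$;
* **(b)** the indicator words of the $k$-subsets of $[n]$, with $q=2$;
* **(c)** the permutations of $[n]$, with $q=n$.

Fix $t\ge1$. A **pattern** is an assignment of letters to at most $t$ positions, and the empty pattern is allowed. Let $\phi(b)$ be the $0$–$1$ vector recording which patterns occur in the word $b$. For a set or list $T$ of words, let $\phi(T)=\sum_{b\in T}\phi(b)$. Put
$$\bar\phi=\phi(B)/|B|,\qquad z=N\bar\phi,\qquad \mathcal S_0=\{T\subseteq B:\phi(T)=z\}.$$
The empty pattern forces $|T|=N$. In the three cases, $\mathcal S_0$ consists of the simple orthogonal arrays of strength $t$, the simple $t$-$(n,k,\lambda)$ designs, and the $t$-wise uniform sets of permutations, each of size $N$.

Let $L$ be the lattice generated by the vectors $\phi(b)$. Call $N$ **admissible** if $z\in L$, which is necessary for $\mathcal S_0$ to be non-empty.

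**Theorem 1.** *There are an absolute constant $C$ and a randomised algorithm with the following property. Suppose that $N$ is admissible and*
$$N_0:=\min(N,|B|-N)\ \ge\ (qn)^{Ct^2}.$$
*Then the algorithm outputs a member of $\mathcal S_0$ in expected time $N^{O(1)}$, and the law of the output is within total variation distance $N_0^{-1/5}$ of uniform.*

All implied constants in this paper are absolute. The parameters $q$, $k$ and $t$ may grow with $n$.

By taking complements, we may assume that $N\le|B|/2$. The algorithm is then as follows. The norm is defined in Section 3.2, absorbers in Section 3.4, and the parameters $\ell$ and $R$ in Section 3.5.

> **Algorithm A.** Plant and Contract: sampling from $\mathcal S_0$.
>
> 1. *Plant.* Generate an absorber $X$ of radius $R$. This is a list of words, divided into switches that can be flipped separately. Repeat until all its words and their flipped versions are distinct, and let $F$ be the set of all these words.
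> 2. *Expand.* Choose a uniformly random set $W\subseteq B\setminus F$ of size $N-|F|/2$. Its error is $y=z-\phi(X)-\phi(W)$.
> 3. *Contract.* Run $N^3$ steps of the lazy Metropolis chain on $W$ with energy $H(y)=\sqrt{\ell^2+\|y\|^2}$. If $\|y\|>R$ at the end, return to step 2.
> 4. Flip switches of $X$ to obtain a set $A$ with $\phi(A)=\phi(X)+y$. Output $A\cup W$.

### 1.2 Special cases

In the range of Theorem 1, the results of Kuperberg, Lovett and Peled identify admissibility with the usual divisibility conditions in cases (a) and (b). In case (a), the condition is $q^t\mid N$. In case (b), it is that $N\binom ks/\binom ns$ is an integer for all $s\le t$. In case (c), the proof of Lemma 3 shows that the admissible sizes are the multiples of an integer of size $n^{O(t)}$.

A partial Hadamard matrix is a $\pm1$ matrix with pairwise orthogonal rows. A Boolean function is $t$-resilient if it is balanced and remains so when any $t$ variables are fixed.

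**Corollary 2.** *The following can be sampled asymptotically uniformly, in expected time polynomial in the size of the output:*

1. *$n\times N$ partial Hadamard matrices with no two columns equal or opposite, if $4\mid N$ and $(2n)^{4C}\le N\le2^{n-2}$;*
2. *truth tables of $t$-resilient functions of $n$ variables, if $(2n)^{Ct^2}\le2^{n-1}$.*

*Proof.* Normalise the columns of such a matrix to have first entry $1$, and delete the first row. The columns then form a simple binary orthogonal array of strength two, and each array arises from exactly $2^NN!$ matrices. A function is $t$-resilient exactly when its support is an orthogonal array of strength $t$ and size $2^{n-1}$. ∎

## 2 Motivating examples

We illustrate the switches on binary words. Nothing in this section is used in the proofs. Let $N_i$ count the words with a $1$ in position $i$, and let $N_{ij}$ count those with a $1$ in both $i$ and $j$.

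### 2.1 Strength one

To increase $N_1$ and leave every other $N_i$ unchanged, take any word beginning with $0$ and flip its first bit. A random array already contains many such switches.

### 2.2 Strength two

Suppose we want to increase $N_{12}$ and leave every other $N_i$ and $N_{ij}$ unchanged. The classical move replaces $(0,1,r)$ and $(1,0,r)$ with $(1,1,r)$ and $(0,0,r)$. It needs two words with the same tail $r$, so planting it in a small random array would be obvious.

Instead, take two equally large groups of words, the first beginning with $0$ and the second with $1$. Arrange that the groups have equal numbers of ones in each position $3,\dots,n$, and that the first group has one extra in position $2$. Flipping the first bit of every word in both groups has the desired effect.

The condition on the tails now has strength one, and can be met separately in each position. If the groups are large, it leaves any few of the tails nearly independent. In the same way, a solution of strength $t-1$ gives a switch of strength $t$, and enough such switches give a solution of strength $t$.

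## 3 Designs of strength $t$

### 3.1 Introduction

Sampling has mostly been studied at strength one. Case (b) with $k=2$ is then the problem of sampling regular graphs. McKay and Wormald (1990) and Zhao (2013) treat it by repairing a random multigraph, and a recent preprint proves polynomial mixing of the switch chain for all degree sequences (OpenAI, 2026). For larger $k$, Dyer et al. (2021) sample hypergraphs with given degrees by rejection from bipartite graphs.

At higher strength, the main results in our setting concern existence and enumeration. Canfield et al. (2010) counted binary orthogonal arrays, and de Launey and Levin (2010) counted partial Hadamard matrices. Kuperberg, Lovett and Peled (2017) proved existence in all three cases at size $(qn)^{O(t)}$, with asymptotic counts in cases (a) and (b). Markov chains on such families can be built from Markov bases (Diaconis and Sturmfels, 1998), but this gives no bound on mixing. To our knowledge, for $t\ge2$ and polynomial $N$, no polynomial-time sampler with a proof of asymptotic uniformity was known for any of the three families.

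We borrow several ideas besides Zhao's.

* Absorbers go back to Rödl, Ruciński and Szemerédi (2006), and absorption is central to Keevash's (2014) construction of designs.
* Hiding a useful linear relation inside a nearly uniform object is the idea behind Ajtai's (1999) lattice trapdoors.
* Spread distributions come from the study of thresholds (Frankston et al., 2021), and Sah, Sawhney and Simkin (2023) combined them with absorption. Our last step is a planted second moment calculation like that of Mossel et al. (2022).
* Section 3.2 uses signed designs, as in Graver and Jurkat (1973) and Wilson (1973). Section 3.3 adapts the local limit theorem of Kuperberg, Lovett and Peled.
* Section 3.5 uses the local-to-global method for spectral gaps (Knabe, 1988; Oppenheim, 2018).

The new ingredients are the recursive construction of spread switches and their use in sampling.

From now on, let $K=(qn)^t$. The number of patterns is $D\le2K$. We have $|B|\le q^n$, and $|B|\le n^{\min(k,n-k)}$ in case (b), so the hypothesis of Theorem 1 implies
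$$n\ge4t,\qquad\text{and}\quad t\le k\le n-t\ \text{ in case (b)}.\tag{1}$$
Sections 3.2 and 3.4 use only (1). We write $(x)_j$ for the falling factorial.

### 3.2 The lattice

Let $\mathcal V$ be the real span of $L$, and let $d=\dim\mathcal V\le D$. Let $\Gamma=\mathbb E_b[\phi(b)\phi(b)^{\mathsf T}]$, where $b$ is uniform in $B$. Its entries are explicit rational numbers. Using the pseudoinverse $\Gamma^+$, equip $\mathcal V$ with the inner product $\langle y,y'\rangle=y^{\mathsf T}\Gamma^+y'/d$. Then
$$y=d\,\mathbb E_b\big[\langle y,\phi(b)\rangle\phi(b)\big],\qquad \mathbb E_b\langle y,\phi(b)\rangle^2=\frac{\|y\|^2}d,\qquad y_\varnothing=d\langle y,\bar\phi\rangle,\tag{2}$$
where $y_\varnothing$ is the coordinate of the empty pattern.

In each case, a group acts transitively on $B$ and permutes the patterns. In case (a) it permutes the letters at each position, and otherwise it permutes the positions. It preserves $L$ and the inner product. Since $\mathbb E_b\|\phi(b)\|^2=\operatorname{tr}(\Gamma^+\Gamma)/d=1$, it follows that $\|\phi(b)\|=1$ for every $b$.

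Fix $b_*\in B$. Let $G$ be the set of words of $B$ that differ from $b_*$ in at most $4t$ positions, so that $|G|\le2K^4$.

**Lemma 3.**

1. *The vectors $\phi(g)$, for $g\in G$, generate $L$.*
2. *There are a positive integer $Q\le K^{O(1)}$ and linear forms $\kappa_g$ on $\mathcal V$, integer-valued on $L$, such that*
$$Qy=\sum_{g\in G}\kappa_g(y)\phi(g),\qquad|\kappa_g(y)|\le K^{O(1)}\|y\|.$$
*Moreover, $Qd\langle\phi(b),\phi(b')\rangle$ is an integer for all $b,b'\in B$.*
3. *Given $y\in L$, one can find integers $c_g$ with $y=\sum_gc_g\phi(g)$ and $|c_g|\le K^{O(1)}(1+\|y\|)$, in time polynomial in $K$ and the bit length of $y$.*

*Proof.* **Part 1.** Given $b\in B$, we interpolate between $b_*$ and $b$ by words $b(\xi)$, where $\xi$ is a string of bits. In case (a), bit $i$ chooses between the two letters at position $i$. In the other cases, $b$ is obtained from $b_*$ by a permutation of positions, and every permutation is a product of two involutions. Give each transposition in each involution its own bit, and apply it only if that bit is $1$.

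Any one letter of $b(\xi)$ can be found by adaptively reading at most two bits. Hence $\phi(b(\xi))$ is a multilinear polynomial in $\xi$ of degree at most $2t$. By inclusion–exclusion, its coefficients are integer combinations of its values at strings with at most $2t$ ones, and for those strings $b(\xi)\in G$. Evaluating at the all-ones string proves the claim.

**Part 2.** Let $\mu_j$ be the law of the word obtained from $b_*$ by choosing $j$ positions uniformly and randomising them. In case (a) we resample their letters, and otherwise we apply a uniform permutation $\tau$ of these positions. Thus $\mu_n$ is uniform on $B$.

We claim that for $2t\le j\le n$, the $\mu_j$-probability of any assignment to $r\le2t$ positions is a polynomial in $j$ of degree at most $r$. In case (a), this holds because the chosen set meets the $r$ positions in a prescribed $s$-subset with probability $(j)_s(n-j)_{r-s}/(n)_r$.

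In the other cases, the assignment is a disjoint union of events $\{\tau(x_i)=x_i'\text{ for }i\le r\}$, where the $x_i$ are distinct and the $x_i'$ are distinct. Suppose $x_i\ne x_i'$ for exactly $e$ indices, and that these $x_i$ and $x_i'$ together occupy $u$ positions, so that $e\le u\le2e$. The chosen set must contain these $u$ positions. Summing over the number $s$ of the other $x_i$ that it contains, the event has probability
$$\sum_{s=0}^{r-e}\binom{r-e}s\frac{(j)_{u+s}\,(n-j)_{r-e-s}}{(n)_{u+r-e}\,(j)_{e+s}}.$$
Since $(j)_{u+s}/(j)_{e+s}=(j-e-s)_{u-e}$, this is a polynomial of degree at most $r$, as claimed.

By Lagrange interpolation, the signed measure
$$\sigma=\sum_{j=2t}^{4t}\mu_j\prod_{\substack{2t\le i\le4t\\ i\ne j}}\frac{n-i}{j-i}$$
agrees with the uniform measure on all assignments to at most $2t$ positions. It is supported on $G$. Its values have absolute value at most $K^{O(1)}$ and common denominator $Q_1=(2t)!\,(n)_{4t}\,q^{4t}$. In particular, $Q_1\bar\phi\in L$. Replacing the expectation in the first identity of (2) by $\sigma$ gives
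$$y=\sum_{g\in G}\sigma(g)\,d\langle y,\phi(g)\rangle\,\phi(g).$$

Next, $\Pi(b,b')=d\langle\phi(b),\phi(b')\rangle$ is the reproducing kernel of the span of the pattern indicators, with respect to the uniform measure on $B$. We bound its denominators.

* In case (a), $\Pi(b,b')=\sum_{|I|\le t}\prod_{i\in I}(q\mathbf 1_{b_i=b_i'}-1)$ is an integer.
* In case (c), the span is invariant under left and right multiplication. So $\Pi(b,b')=\sum_\chi\chi(1)\chi(b^{-1}b')$, summed over some set of irreducible characters of $S_n$. This is an integer.
* In case (b), the span is the sum of the first $t+1$ eigenspaces of the Johnson scheme. With $x=k-|b\cap b'|$, their kernels are Hahn polynomials (Delsarte, 1978), and
$$\Pi(b,b')=\sum_{j=0}^t\left[\binom nj-\binom n{j-1}\right]\sum_{i=0}^j(-1)^i\frac{\binom ji\binom{n+1-j}i\binom xi}{\binom ki\binom{n-k}i}.$$
The denominator divides $(k)_t(n-k)_t$.

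Thus $\Pi$ has a common denominator $Q_2\le K^2$. Take $Q=Q_1Q_2$ and $\kappa_g(y)=Q\sigma(g)\,d\langle y,\phi(g)\rangle$.

**Part 3.** By part 1, the system $y=\sum_gu_g\phi(g)$ has an integer solution, and integer linear systems can be solved in polynomial time (Kannan and Bachem, 1979). Write $u_g=Qu_g'+u_g''$ with $0\le u_g''<Q$, and let $y'=\sum_gu_g'\phi(g)\in L$. Then $Qy'=y-\sum_gu_g''\phi(g)$, so $\|y'\|\le\|y\|+|G|$. Take $c_g=u_g''+\kappa_g(y')$. ∎

### 3.3 Local statistics of a uniform design

Let $L^*=\{\theta\in\mathcal V:\langle\theta,y\rangle\in2\pi\mathbb Z\text{ for all }y\in L\}$. Let $\Omega$ be the set of points of $\mathcal V$ that are at least as close to $0$ as to any other point of $L^*$. Write $\theta_b=\langle\theta,\phi(b)\rangle$, and let $[\alpha]$ be the distance from $\alpha$ to $2\pi\mathbb Z$.

**Lemma 4.** *The set $\Omega$ contains the unit ball, and every $\theta\in\Omega$ satisfies $\|\theta\|^2\le K^{O(1)}\,\mathbb E_b\big([\theta_b]^2\big)$.*

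*Proof.* A non-zero $\theta\in L^*$ has $|\theta_b|\ge2\pi$ for some $b$, so it has norm at least $2\pi$. This gives the first claim. The vectors $2\pi Qd\,\phi(b)$ lie in $L^*$ and span $\mathcal V$, so $\Omega$ has radius at most $\pi Qd^2$.

Let $\theta\in\Omega$, and define $\varepsilon\ge0$ by $\varepsilon^2=|G|\,\mathbb E_b([\theta_b]^2)$. Averaging over the transitive symmetry group, we may replace $\theta$ by one of its images and assume $\sum_{g\in G}[\theta_g]^2\le\varepsilon^2$. Write $\theta_g\equiv\varepsilon_g\pmod{2\pi}$ with $|\varepsilon_g|\le\varepsilon$, and define $\theta'\in\mathcal V$ by
$$Q\langle\theta',y\rangle=\sum_g\kappa_g(y)\varepsilon_g.$$
By Lemma 3, we have $\|\theta'\|\le K^{O(1)}\varepsilon$ and $Q\langle\theta-\theta',y\rangle\in2\pi\mathbb Z$ for all $y\in L$.

Hence each $\langle\theta-\theta',\phi(g)\rangle$ is a multiple of $2\pi/Q$ lying within $\varepsilon+\|\theta'\|$ of $2\pi\mathbb Z$. If $\varepsilon+\|\theta'\|<2\pi/Q$, then $\theta-\theta'\in L^*$ by Lemma 3(1), so $\|\theta\|\le\|\theta'\|\le K^{O(1)}\varepsilon$. Otherwise $\varepsilon\ge K^{-O(1)}$, and the bound on the radius of $\Omega$ gives the same conclusion. ∎

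Let $p=N/|B|$, and let $T_p$ contain each word of $B$ independently with probability $p$. Conditioned on $\phi(T_p)=z$, its law is the uniform measure $U$ on $\mathcal S_0$.

**Lemma 5.** *Suppose that $N$ is admissible and $K^C\le N\le|B|/2$, with $C$ sufficiently large. Let $1\le f\le N^{1/3}$. There are $\delta\le K^{O(1)}f^2(\log N)^3/N$ and $p_0\ge\frac13(2N+1)^{-D}$ such that, whenever $A\subseteq F\subseteq B$ and $|F|\le f$,*
$$\mathbb P\big[\phi(T_p)=z\mid T_p\cap F=A\big]=(1+O(\delta))\,p_0,\tag{3}$$
$$U\big[T\cap F=A\big]=(1+O(\delta))\,p^{|A|}(1-p)^{|F\setminus A|}.\tag{4}$$

*Proof.* Let $v=\phi(A)-p\phi(F)$, so that $\|v\|\le f$. The conditional characteristic function of $\phi(T_p)-z\in L$ is
$$\psi(\theta)=e^{i\langle\theta,v\rangle}\prod_{b\notin F}e^{-ip\theta_b}\big(1-p+pe^{i\theta_b}\big).$$
By Fourier inversion, the left side of (3) equals $|\Omega|^{-1}\int_\Omega\operatorname{Re}\psi$.

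Since $p\le\frac12$, we have $|1-p+pe^{i\alpha}|\le e^{-cp[\alpha]^2}$ for an absolute constant $c>0$. Also,
$$p\sum_{b\notin F}[\theta_b]^2\ge N\,\mathbb E_b\big([\theta_b]^2\big)-f\|\theta\|^2.$$
By Lemma 4, there is $\beta$ with $K^{-O(1)}\le\beta\le1/(4d)$ such that $|\psi(\theta)|\le e^{-\beta N\|\theta\|^2}$ on $\Omega$. The same bound holds on all of $\mathcal V$ for the Gaussian
$$\psi_0(\theta)=e^{-(1-p)N\|\theta\|^2/(2d)},$$
whose integral $J$ is at least $(2\pi/N)^{d/2}$.

Define $r$ by $\beta Nr^2=d\log(1/\beta)+2\log N$. Then $r^2\le K^{O(1)}(\log N)/N<1$, and
$$\int_{\|\theta\|>r}e^{-\beta N\|\theta\|^2}\,d\theta\le e^{-\beta Nr^2/2}\Big(\frac{2\pi}{\beta N}\Big)^{d/2}\le\frac JN.$$
For $\|\theta\|\le r$, expand the logarithm of each factor of $\psi$ to third order. The odd-order terms are imaginary, and $p\sum_{b\in B}\theta_b^2=N\|\theta\|^2/d$ by (2). Hence
$$|\psi|=\psi_0\,e^{O(fr^2+Nr^4)},\qquad\arg\psi=O(fr+Nr^3).$$
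So both $|\psi|$ and $\operatorname{Re}\psi$ equal $(1+O(\delta))\psi_0$ on this ball. This proves (3) with $p_0=J/|\Omega|$.

Taking $F=\varnothing$, every value of $\phi(T_p)$ has probability at most $|\Omega|^{-1}\int_\Omega|\psi|=(1+O(\delta))p_0$. With probability at least $\frac12$ we have $|T_p|\le2N$, and on that event $\phi(T_p)$ takes at most $(2N+1)^D$ values. This gives the lower bound on $p_0$. Finally, (4) follows from Bayes' rule, by dividing (3) by its case $F=\varnothing$. ∎

**Remark 6.** Let $B=\{0,1\}^n$. By (4) and Hoeffding's inequality, the expected number of pairs of words at distance at most $n/4$ in a uniform design is at most $N^2e^{-n/8}$. For polynomial $N$, the classical move of Section 2.2 is therefore almost never available.

### 3.4 Spread switches

A **move** is one of the following involutions $\gamma$ of $B$. In case (a), it interchanges two given letters at a given position. Otherwise, it interchanges two given positions.

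Our lists have a fixed length, but may contain a blank symbol $*$, with $\phi(*)=0$ and $\gamma(*)=*$. Moves act on lists entry by entry.

**Definition 7.** A random list $X$ is **$\Lambda$-spread** if, for every set $I$ of indices and all words $x_i\in B$,
$$\mathbb P[X_i=x_i\text{ for all }i\in I]\le(\Lambda/|B|)^{|I|}.$$
Suppose $\gamma b\ne b$. A **switch** for the step $b\to\gamma b$ is a random list $X$, containing no word fixed by $\gamma$, that always satisfies
$$\phi(\gamma X)-\phi(X)=\phi(\gamma b)-\phi(b).$$
To **flip** the switch is to replace $X$ by $\gamma X$. A **relation** for $b$ is a random list, divided into two parts $X^+$ and $X^-$, that always satisfies $\phi(X^+)-\phi(X^-)=\phi(b)$.

The one-word list $(b)$ is a switch, but it is not spread. We need switches with the same effect whose words are unpredictable.

For each $g\in G$, fix a path of at most $4t$ steps from $b_*$ to $g$. Given $R$, let $M\le K^{O(1)}(1+R)$ be an integer bounding the coefficients in Lemma 3(3) for $\|y\|\le R$. An **absorber of radius $R$** is a concatenation of independent switches, with $M$ for each step of each path and $M$ for each reversed step. If the switches are $\Lambda$-spread, then so is the absorber.

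**Lemma 8.** *Let $X$ be an absorber of radius $R$, and let $y\in L$ satisfy $y_\varnothing=0$ and $\|y\|\le R$. In time polynomial in $K$ and $R$, one can find switches whose flipping adds $y$ to $\phi(X)$.*

*Proof.* Take $c_g$ from Lemma 3(3). Since $\sum_gc_g=y_\varnothing=0$, we have $y=\sum_gc_g(\phi(g)-\phi(b_*))$. For each step of the path to $g$, flip $|c_g|$ switches, using those of the reversed step if $c_g<0$. ∎

**Proposition 9.** *Every step has a $(2qn)^{2t}$-spread switch of length $K^{O(t)}$, which can be generated in expected time $K^{O(t)}$.*

*Proof.* We use induction on the strength $s\le t$, over all ground sets with word length at most $n$ and alphabet size at most $q$ that satisfy (1) with $s$ in place of $t$. In all bounds, $q$, $n$ and $K$ keep their original values. With $c=(qn)^2$, we construct

* relations of strength $s\ge0$ that are $(4c)^s$-spread;
* switches of strength $s\ge1$ that are $c(4c)^{s-1}$-spread.

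For $s=0$, let $X^+$ be a single uniform word and let $X^-$ be empty.

*From relations of strength $s-1$ to switches of strength $s$.* Let $J$ be the set of one or two positions where $b$ and $\gamma b$ differ. Let $B'$ be the set of ways of filling the other positions so as to extend $b|_J$ to a word of $B$. In our three cases, $B'$ consists of words with one position fewer, subsets with two positions and one element fewer, or permutations with two letters fewer. So it satisfies (1) at strength $s-1$, and $|B|/|B'|\le c$.

For $r\in B'$, let $\hat r\in B$ be the completed word, and let $\phi'(r)$ be the pattern vector of $r$ at strength $s-1$. A pattern that avoids $J$ occurs in both or neither of $\hat r$ and $\gamma\hat r$. A pattern that meets $J$ has at most $s-1$ positions outside $J$. So there is a linear map $\Phi$ such that
$$\phi(\gamma\hat r)-\phi(\hat r)=\Phi\big(\phi'(r)\big)\qquad\text{for all }r\in B'.$$

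Write $b=\hat r_0$, take a relation $(Y^+,Y^-)$ for $r_0$, and put $X=(\hat Y^+,\gamma\hat Y^-)$. Since $\gamma$ is an involution,
$$\phi(\gamma X)-\phi(X)=\Phi\big(\phi'(Y^+)-\phi'(Y^-)\big)=\phi(\gamma b)-\phi(b).$$
No word of $X$ is fixed by $\gamma$. Each entry of $X$ determines the corresponding entry of the relation, so the spread constant grows by a factor of at most $|B|/|B'|\le c$.

*From switches of strength $s$ to relations of strength $s$.* Suppose the switches are $\Lambda$-spread, where $\Lambda\ge1$. Generate an absorber of radius $4d$, and let $m$ be its length and $a$ its number of non-blank entries. Let $X^+$ consist of the absorber and one uniform word. Let $X^-$ consist of $a$ independent uniform words and $m-a$ blanks. The error
$$y=\phi(b)-\phi(X^+)+\phi(X^-)$$
lies in $L$ and satisfies $y_\varnothing=0$ and $\|y\|\le2m+2$.

While $\|y\|>4d$, draw independent uniform words $x$ and $x'$. Append one to $X^+$ and the other to $X^-$, in whichever order gives the smaller new error $y'$.

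Put $u=\phi(x)-\phi(x')$, so that $\|u\|\le2$. By (2), $\mathbb E\langle y,u\rangle^2=2\|y\|^2/d$, and hence $\mathbb E|\langle y,u\rangle|\ge\|y\|/d$. Also $\|y'\|^2\le\|y\|^2-2|\langle y,u\rangle|+4$. Therefore
$$\mathbb E\|y'\|\le\frac{\mathbb E\|y'\|^2+\|y\|^2}{2\|y\|}\le\|y\|-\frac1d+\frac2{\|y\|}\le\|y\|-\frac1{2d}.$$
By optional stopping, the expected number of rounds is at most $4d(m+1)$. Allow $8d(m+1)$ rounds, and restart the construction if they do not suffice. Each attempt succeeds with probability at least $\frac12$. On success, fill the unused places with blanks and cancel the remaining error by Lemma 8. The result is a relation.

To check the spread, imagine that all the randomness of one attempt is drawn in advance. It consists of independent blocks, each of which is a switch, a single word or a pair of words. In the final list, each block occupies fixed places, and is either blank or in one of at most two versions. Each version is $\Lambda$-spread.

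A non-empty index set $I$ meets at most $|I|$ blocks. A union bound over their versions gives
$$\mathbb P[\text{the attempt succeeds and }X_i=x_i\text{ for all }i\in I]\le2^{|I|}(\Lambda/|B|)^{|I|},$$
however the versions were selected. Conditioning on success costs a further factor of at most $2\le2^{|I|}$, so the relation is $4\Lambda$-spread.

Each round of the induction multiplies the bounds on length and expected time by $K^{O(1)}$. ∎

### 3.5 Expand and Contract

Assume from now on the hypotheses of Theorem 1, with $N\le|B|/2$. In Algorithm A, take
$$\ell=C_0\sqrt N,\qquad R=\lceil KN^{1/4}\log N\rceil,\qquad\Lambda=(2qn)^{2t},$$
and use the switches of Proposition 9. Here $C_0$ is a large absolute constant, and $C$ is chosen after $C_0$. The absorber has length
$$m\le K^{O(t)}N^{1/4}\log N.\tag{5}$$
Since $N\ge K^{Ct}$, we may assume that $R\le\ell$, $4m\le N^{1/3}$ and $16m^2\Lambda^2\le N$.

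Let $\gamma_i$ be the move of the switch containing index $i$. The probability that two of the non-blank pairs $\{X_i,\gamma_iX_i\}$ intersect is at most $4\binom m2\Lambda^2/|B|\le\frac12$. So step 1 takes at most two attempts on average, and the list it accepts is $2\Lambda$-spread.

Fix this list, and let $h=N-|F|/2$. The chain in step 3 stays put with probability $\frac12$. Otherwise it picks $w\in W$ and $b\in B$ uniformly. If $b\notin W\cup F$, it replaces $w$ by $b$ with probability $\min(1,e^{H(y)-H(y')})$, where $y'$ is the proposed new error. The chain is irreducible and reversible, with stationary law $\pi(W)\propto e^{-H(y)}$.

**Lemma 10.** *After $N^3$ steps, the law of $W$ is within $1/N$ of $\pi$ in total variation. Moreover, $\pi[\|y\|>R]\le1/N$.*

*Proof.* The function $H$ is the restriction of a Euclidean norm to an affine hyperplane at distance $\ell$ from the origin. So it is convex and $1$-Lipschitz, and its second and third derivatives have operator norms $O(\ell^{-1})$ and $O(\ell^{-2})$.

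*Two words.* List the elements of $W\sim\pi$ in a uniformly random order, and condition on all but two of them. The remaining words $x,x'$ are distinct members of a set of size at least $|B|/3$. Let $y_0$ be the error with these two words omitted. Taylor's theorem gives
$$e^{-H(y_0-\phi(x)-\phi(x'))}\ \propto\ \omega(x,x'):=\alpha(x)\alpha(x')\Big(1-\nabla^2H(y_0)[\phi(x),\phi(x')]+O(\ell^{-2})\Big),$$
where $\alpha(x)\propto e^{-H(y_0-\phi(x))}$ is a probability vector. Its entries differ by factors of at most $e^2$.

The joint law of $x,x'$ is proportional to $\omega(x,x')\mathbf 1_{x\ne x'}$. The Hessian is positive semidefinite and $\omega(x,x)>0$, so every function $g$ with $\sum_x\alpha(x)g(x)=0$ satisfies
$$\sum_{x\ne x'}\omega(x,x')g(x)g(x')\le O(\ell^{-2})\sum_x\alpha(x)g(x)^2.$$
Also $\sum_{x'\ne x}\omega(x,x')\ge\alpha(x)/2$. Let $\Psi$ be the self-adjoint Markov operator $\Psi g(x)=\mathbb E[g(x')\mid x]$. By the Courant–Fischer theorem, its second largest eigenvalue is at most $O(\ell^{-2})$. For large $C_0$, this is at most $\lambda:=1/(2N)$.

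*All words.* For a function $f$ of the ordered list, let $\Delta_if$ be $f$ minus its conditional expectation given all entries except the $i$th. Suppose $f$ is symmetric, and condition on all entries except the $i$th and $j$th, which we call $x$ and $x'$. Up to an additive constant, we can write
$$f=g(x)+g(x')+f^\perp,$$
where $g$ has mean zero and $f^\perp$ is orthogonal to every function of one variable. Then $\Delta_if=g(x)-\Psi g(x')+f^\perp$, and similarly for $\Delta_jf$. Hence
$$\langle\Delta_if,\Delta_jf\rangle=\|f^\perp\|^2-\langle g,\Psi(1-\Psi^2)g\rangle,\qquad\|\Delta_if\|^2=\|f^\perp\|^2+\langle g,(1-\Psi^2)g\rangle,$$
where inner products of functions are taken in $L^2$. It follows that $\langle\Delta_if,\Delta_jf\rangle\ge-\lambda\|\Delta_if\|^2$, and this remains true after averaging over the conditioning.

The operator $\mathcal L=\sum_i\Delta_i$ preserves symmetric functions, and for these,
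$$\|\mathcal Lf\|^2\ge\big(1-(h-1)\lambda\big)\sum_i\|\Delta_if\|^2\ge\tfrac12\langle f,\mathcal Lf\rangle.$$
So its non-zero eigenvalues on symmetric functions are at least $\frac12$. Thus the heat-bath chain on $h$-sets, which resamples one random element from its conditional law, has spectral gap at least $1/(2h)$.

The heat-bath chain makes any given replacement with probability at most $3e^2/(h|B|)$. Our chain makes it with probability at least $e^{-2}/(2h|B|)$. Comparing Dirichlet forms, our chain has gap $\Omega(1/N)$.

A lazy reversible chain with gap $\eta$ is within $e^{-\eta j}/\min\pi$ of stationarity after $j$ steps. Here $\|y\|\le2N$ and $\log|B|\le K$, so $\min\pi\ge e^{-(K+2)N}$. This proves the first claim.

*The error.* Apply (3), with $A$ the set of words in $X$. It shows that a proportion at least $\frac14(2N+1)^{-D}$ of the $h$-subsets of $B\setminus F$ have $y=0$. If $\|y\|>R$, then $H(y)-H(0)\ge R^2/(3\ell)$. Therefore
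$$\pi[\|y\|>R]\le4(2N+1)^De^{-R^2/(3\ell)}\le1/N.\qquad∎$$

### 3.6 Uniformity

*Proof of Theorem 1.* The error $y$ always lies in $L$ and has $y_\varnothing=0$. So step 4 is possible by Lemma 8, and the output lies in $\mathcal S_0$. By Proposition 9 and Lemma 10, the expected running time is $N^{O(1)}$.

Consider the ideal algorithm which, given $X$, draws $W$ exactly from $\pi$ conditioned on $\|y\|\le R$. By Lemma 10, its output differs from that of Algorithm A by $O(1/N)$ in total variation. This remains true if acceptance probabilities are computed only to within $N^{-5}$. It therefore suffices to analyse the ideal algorithm.

The weight of $W$ depends only on $y$, and $A$ is determined by $X$ and $y$. So given $X$ and $y$, the set $W$ is uniform among the subsets of $B\setminus F$ with $\phi(W)=z-\phi(A)$. In other words, the output is uniform on
$$\mathcal E=\{T\in\mathcal S_0:T\cap F=A\}.$$
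Its density with respect to $U$ is thus $\rho(T)=\mathbb E[\mathbf 1_{T\in\mathcal E}/U(\mathcal E)]$.

Take two independent runs, marked by subscripts $1$ and $2$. The intersection $\mathcal E_1\cap\mathcal E_2$ is either empty or prescribes $T$ on $F_1\cup F_2$. By (4) with $f=4m$,
$$\mathbb E_U[\rho^2]=\mathbb E\,\frac{U(\mathcal E_1\cap\mathcal E_2)}{U(\mathcal E_1)U(\mathcal E_2)}\le(1+O(\delta))\,\mathbb E\Big[p^{-|A_1\cap A_2|}(1-p)^{-|(F_1\setminus A_1)\cap(F_2\setminus A_2)|}\Big].$$

Let $X$ be the list of the first run, and let $Z$ be the set of indices $i$ for which $\{X_i,\gamma_iX_i\}$ meets $F_2$. Each non-blank index contributes one word to $A_1$ and one to $F_1\setminus A_1$. So the quantity in square brackets is at most
$$(2/p)^{|Z|}\le\sum_{I\subseteq Z}(2/p)^{|I|}.$$
This bound does not depend on which switches were flipped.

Condition on $F_2$. The event $i\in Z$ requires $X_i$ to lie in $F_2\cup\gamma_iF_2$, which has at most $4m$ elements. Since $X$ is $2\Lambda$-spread, $\mathbb P[I\subseteq Z]\le(8m\Lambda/|B|)^{|I|}$. Summing over $I$ and using $p|B|=N$ gives
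$$\mathbb E_U[\rho^2]\le(1+O(\delta))\Big(1+\frac{16m\Lambda}N\Big)^m\le1+\frac{K^{O(t)}(\log N)^5}{\sqrt N},$$
where the last step uses (5).

By the Cauchy–Schwarz inequality, the total variation distance from $U$ is at most $\frac12(\mathbb E_U[\rho^2]-1)^{1/2}$. Including the earlier error of $O(1/N)$, the output of Algorithm A is within
$$K^{O(t)}N^{-1/4}(\log N)^{5/2}$$
of uniform. This is at most $N^{-1/5}$ when $N\ge K^{Ct}$ and $C$ is large. ∎

## 4 Conclusion

For every fixed strength, Theorem 1 gives asymptotically uniform samples of polynomial-size orthogonal arrays, block designs and $t$-wise permutations in polynomial time. Two natural strengthenings remain open.

The first is to reduce the threshold from $(qn)^{O(t^2)}$ to $(qn)^{O(t)}$, the size at which existence is known. The loss occurs only in Proposition 9, where each increase in strength uses a whole absorber of the previous strength. Efficiently generated $K^{O(1)}$-spread switches of length $K^{O(1)}$ would close the gap with no other change to the proof.

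The second is to achieve any prescribed accuracy at a fixed size $N$. Our error comes mainly from the planting, so running the chain for longer does not remove it. A rejection step could correct it, given an efficient way to estimate the density $\rho$.

## References

M. Ajtai (1999). Generating hard instances of the short basis problem. *Proc. ICALP*.

E. R. Canfield, Z. Gao, C. Greenhill, B. D. McKay and R. W. Robinson (2010). Asymptotic enumeration of correlation-immune Boolean functions. *Cryptogr. Commun.* 2.

W. de Launey and D. A. Levin (2010). A Fourier-analytic approach to counting partial Hadamard matrices. *Cryptogr. Commun.* 2.

P. Delsarte (1978). Hahn polynomials, discrete harmonics, and $t$-designs. *SIAM J. Appl. Math.* 34.

P. Diaconis and B. Sturmfels (1998). Algebraic algorithms for sampling from conditional distributions. *Ann. Statist.* 26.

M. Dyer, C. Greenhill, P. Kleer, J. Ross and L. Stougie (2021). Sampling hypergraphs with given degrees. *Discrete Math.* 344.

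K. Frankston, J. Kahn, B. Narayanan and J. Park (2021). Thresholds versus fractional expectation-thresholds. *Ann. of Math.* 194.

J. E. Graver and W. B. Jurkat (1973). The module structure of integral designs. *J. Combin. Theory Ser. A* 15.

R. Kannan and A. Bachem (1979). Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix. *SIAM J. Comput.* 8.

P. Keevash (2014). The existence of designs. arXiv:1401.3665.

S. Knabe (1988). Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets. *J. Stat. Phys.* 52.

G. Kuperberg, S. Lovett and R. Peled (2017). Probabilistic existence of regular combinatorial structures. *Geom. Funct. Anal.* 27. arXiv:1302.4295.

B. D. McKay and N. C. Wormald (1990). Uniform generation of random regular graphs of moderate degree. *J. Algorithms* 11.

E. Mossel, J. Niles-Weed, N. Sun and I. Zadik (2022). A second moment proof of the spread lemma. Preprint.

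OpenAI (2026). Polynomial mixing of the switch chain for every graphical degree sequence. Preprint, github.com/openai/math.

I. Oppenheim (2018). Local spectral expansion approach to high dimensional expanders, Part I. *Discrete Comput. Geom.* 59.

V. Rödl, A. Ruciński and E. Szemerédi (2006). A Dirac-type theorem for 3-uniform hypergraphs. *Combin. Probab. Comput.* 15.

A. Sah, M. Sawhney and M. Simkin (2023). Threshold for Steiner triple systems. *Geom. Funct. Anal.* 33.

R. M. Wilson (1973). The necessary conditions for $t$-designs are sufficient for something. *Utilitas Math.* 4.

J. Y. Zhao (2013). Expand and Contract: sampling graphs with given degrees and other combinatorial families. arXiv:1308.6627.
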